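\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{define}{Definition}
\newtheorem*{claim}{Claim}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\begin{document}

\title{The three-sphere has exponentially many triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the three-sphere has at most $C^N$ triangulations with $N$ tetrahedra. This answers a question of Ambj{\o}rn, Durhuus, and J\'onsson, and of Gromov. The proof uses Perelman's Ricci flow with surgery, run on orbifolds, to take the sphere apart with a linear amount of local change.
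\end{abstract}
\maketitle

\section{Introduction}

How many triangulations with $N$ tetrahedra does the three-sphere have? Here a triangulation is any collection of tetrahedra with faces glued in pairs, simplicial or not, and we count up to combinatorial isomorphism. For the two-sphere the growth is exponential, because of:

\vspace{2mm}
\noindent{\bf Theorem (Tutte~\cite{Tut}).}
{\em There is a constant $C$ so that there are at most $C^n$ planar graphs with $n$ vertices.}
\vspace{2mm}

We prove the three-dimensional analogue:

\vspace{2mm}
\noindent{\bf Theorem~\ref{Thm:Main}.}
{\em There is a constant $C$ so that the three-sphere has at most $C^N$ triangulations with $N$ tetrahedra.}
\vspace{2mm}

Listing the face pairings of a triangulation takes about $N \log N$ bits. Schleimer~\cite{Sch} and Ivanov~\cite{Iva} showed that when the result is a sphere this fact has a certificate of polynomial length. Theorem~\ref{Thm:Main} says that the sphere itself has a description with $O(N)$ bits. Stacked spheres show that this is sharp up to the constant. Our $C$ comes from compactness arguments and we do not estimate it.

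Theorem~\ref{Thm:Main} also settles the count by vertices, a problem going back to Kalai~\cite{Kal}:

\begin{corollary}
The number of simplicial three-spheres with $n$ vertices is $2^{\Theta(n^2)}$.
\end{corollary}

Indeed, such a sphere has fewer tetrahedra than edges, which gives the upper bound. The lower bound is due to Nevo, Santos, and Wilson~\cite{NSW}. By doubling, Theorem~\ref{Thm:Main} gives an exponential bound for three-balls as well.

The question arose in work of Ambj{\o}rn, Durhuus, and J\'onsson~\cite{ADJ}, whose partition function for three-dimensional gravity converges only if the bound holds. Gromov posed it in~\cite{Gro}. Exponential bounds were known for special classes, such as locally constructible spheres~\cite{DJ, BZ} and geometric triangulations~\cite{AB}. For all spheres Rivasseau~\cite{Riv} gave the bound $N^{N/3+o(N)}$, and Danielsson~\cite{Dan} announced $N^{0.31N}$. Chapuy and Perarnau~\cite{CP} found the growth rate for coloured triangulations of all three-manifolds together; it is superexponential. Equivalent forms of the question appear in~\cite{CEY} and, very recently, in~\cite{DP}. Dual graphs of three-spheres can be expanders~\cite{ALSY}, so small separators are not available.

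The main outside ingredient is Perelman's work~\cite{Per}, in the forms given by Bessi\`eres, Besson, and Maillot~\cite{BBM} and by Bamler~\cite{Bam}. It is stated in Section~\ref{Sec:Perelman}. Several other ideas are borrowed. Counting by encoding local moves is due to Sleator, Tarjan, and Thurston~\cite{STT}. Adding a small curvature penalty to a scalar curvature functional is from Anderson's program~\cite{And}. Our solid tori were suggested by the Horowitz--Myers metric~\cite{HM}, and our spherical caps adapt the collars of Mantoulidis and Schoen~\cite{MS}. Gluing along minimal surfaces and then flowing follows Agol, Storm, and Thurston~\cite{AST}.

\section{Sketch of the proof}

A triangulation with $N$ tetrahedra gives a metric on $S^3$ with bounded geometry and volume $O(N)$. We reduce this to the empty set by {\em moves}: we deform the metric, cut along small surfaces, replace solid tori, and delete small components. The geometry stays bounded and the total volume affected is $O(N)$. Now read the moves backwards. Each costs a bounded number of bits per unit volume, except that undoing a cut requires two distant locations. Those locations turn out to be linked by a planar graph, and Tutte's theorem pays for them (Section~\ref{Sec:Tracking}).

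To find the moves we use a nonnegative energy $\Psi$, initially $O(N)$. We show that $\Psi$ can always be lowered in proportion to the volume affected. Ricci flow does this, once four difficulties are overcome.

First, the flow does not preserve bounded geometry. Where it becomes thin, however, it has almost nonnegative curvature. In the flat thin places we cut along tori and fill in the short curves. We fill with {\em orbifold} solid tori, whose singular cores record where the topology was changed. The whole thin part can then be given positive scalar curvature and conformally inflated (Section~\ref{Sec:Inflating}).

Second, these fillings create bad orbifolds, where Perelman's theory fails. Only small teardrops matter (Section~\ref{Sec:Perelman}), and we remove those using minimal surfaces (Section~\ref{Sec:Teardrops}).

Third, the flow changes the metric everywhere, even when the energy drops very little. So we keep its result only near the places where something happens. This needs a decay estimate (Sections~\ref{Sec:Relaxing} and~\ref{Sec:Splicing}).

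Fourth, the flow may stall at a hyperbolic orbifold. Then the $2\pi$ theorem finds a core which can be refilled, lowering the energy (Section~\ref{Sec:Filling}).

\begin{remark}
The topology of $S^3$ enters the dismantling in two places: Lemma~\ref{Lem:Separate} and Lemma~\ref{Lem:Filling}.
\end{remark}

\section{Definitions}

A prime $k \geq 7$ is fixed in Section~\ref{Sec:Capping}. By an {\em orbifold} $O$ we mean a closed oriented Riemannian three-orbifold, perhaps disconnected or empty, whose singular set is a link with all local groups $\ZZ/k$. (Limits taken in proofs may be noncompact.) The components of the link are the {\em cores}. Removing open neighborhoods of the cores leaves the {\em exterior} of $O$. An embedded two-sphere transverse to the cores is a {\em sphere}, a {\em teardrop}, or a {\em football} according as it meets them in zero, one, or two points.

\begin{define}
An orbifold is {\em admissible} if each component of its exterior embeds in $S^3$. It is {\em $K$-bounded} if $|\Rm| \leq K$ and every unit ball has volume at least $1/K$.
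\end{define}

Pointed $K$-bounded orbifolds form a precompact family. For this, and for Ricci flow on orbifolds, see~\cite{KL}. Local analytic tools, such as elliptic and parabolic estimates and the maximum principle, are applied equivariantly in orbifold charts. A quantity is {\em bounded}, or {\em definite}, if it has an upper, or positive lower, bound in terms of the constants fixed so far. Such bounds never depend on the volume of $O$. The letters $C$ and $c$ denote bounded and definite constants. We write $R$ for scalar curvature.

\begin{define}
Let $O$ and $O'$ be admissible and $D$-bounded. A {\em $D$-move} from $O$ to $O'$ replaces a nonempty compact set $Z \subset O$ by a set $Z'$ and leaves the rest unchanged. It is of one of four kinds.
\begin{enumerate}
\item {\em Deformation.} The metric on $Z$ is changed by a factor of at most $D$.
\item {\em Cut.} Here $Z$ is a collar of a sphere, of a football, or of a torus missing the cores. Correspondingly $Z'$ is two balls, two balls with unknotted singular arcs, or two solid tori with singular cores. These {\em caps}, and $Z$, have intrinsic diameter at most $D$.
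\item {\em Deletion.} Here $Z$ is a component of diameter at most $D$, and $Z'$ is empty.
\item {\em Erasure.} Here $Z$ is a tubular neighborhood of a core and $Z'$ is a nonsingular solid torus. The inclusions of the core in $Z$, and of $\partial Z$ in $Z$ and in $Z'$, are $D$-quasi-isometries of path metrics. There is one variant. Suppose the core meets a teardrop and $Z'$ has the same meridian as $Z$. Then we may erase and at once cut along the resulting sphere; the pair counts as one move.
\end{enumerate}
The {\em size} of the move is the number of unit balls needed to cover $Z$.
\end{define}

\section{Preliminaries}

\begin{lemma}
\label{Lem:Separate}
Let $O$ be admissible. Spheres separate, as do tori missing the cores and footballs meeting one core twice. Cuts preserve admissibility, and so does the teardrop variant of erasure.
\end{lemma}

\begin{proof}
Closed surfaces in $S^3$ separate. A football meets the exterior in an annulus. If both ends lie on one boundary torus, an annulus in that torus completes it to a closed surface. This proves the first statement. For the second, the new exterior comes from the old by cutting along a sphere, annulus, torus, or disk, and then filling any boundary spheres with balls. By Alexander's theorem each component still embeds.
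\end{proof}

\begin{lemma}
\label{Lem:Metric}
Let $T$ be a triangulation of $S^3$ with $N$ tetrahedra. There is a metric on $S^3$ of volume $O(N)$, with definite injectivity radius and with $\Rm$, $\nabla\Rm$, $\nabla^2\Rm$ bounded. There are also points $x_\sigma$, one for each tetrahedron $\sigma$, which are a definite distance apart, and such that adjacent tetrahedra give points at bounded distance.
\end{lemma}

\begin{proof}
Truncate the vertices and edges of a tetrahedron. Fix a symmetric metric on the result which is a product near each face, so that the faces coming from edges are flat unit squares. Glue $N$ copies as in $T$, and let $x_\sigma$ be their centers. An edge of degree $d$ gives a flat boundary annulus of circumference $d$. Let $B_d$ be the hyperbolic disk with that circumference, adjusted to be a product near its boundary. It has area $O(d)$. Attach $B_d \times [0,1]$ along the annulus, for every edge outside a maximal tree of the one-skeleton. The result is the complement of a neighborhood of the tree, so it is a ball. Its volume is $O(N)$ since $\sum d = 6N$. Round the corners, double, and smooth.
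\end{proof}

\subsection{Energy}
Let $0<\tau<1/100$ be a constant, fixed in Section~\ref{Sec:Everywhere}. Put
$$E = \Ric + 2\tau g, \quad u = \tr E = R + 6\tau, \quad y = \Big(1 - \frac{u}{12\tau}\Big)_+, \quad f = f(R) = y^3.$$
So $E = 0$ exactly when the curvature is constantly $-\tau$, and then $f=1$. The function $f$ is convex and nonincreasing, and it vanishes for $R \geq 6\tau$. By {\em the flow} we mean $\partial_t g = -2E$, which is Ricci flow up to rescaling. Under it $\partial_t dV = -u\,dV$ and
\begin{equation}
\label{Eq:Scalar}
\partial_t R = \Delta R + 2|\Ric^\circ|^2 + \tfrac23 R u,
\end{equation}
where $\Ric^\circ$ is the traceless part. As $f' = -y^2/4\tau$, we find
\begin{equation}
\label{Eq:Loss}
\partial_t (f\,dV) = \Delta f\,dV - \Big( f''|\nabla R|^2 + \frac{y^2}{2\tau}|\Ric^\circ|^2 + \frac{y^2u^2}{12\tau} \Big) dV.
\end{equation}
The term in parentheses is at least $y^2|E|^2/4\tau$. Multiplied by $dV\,dt$, it is the {\em loss} of the flow.

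\subsection{Gentle modifications}
A {\em modification} is a sequence of $D$-moves from $(O,g)$ to $(O',g')$, with $D$ bounded, together with a map $\pi \colon O' \to O$ which is the identity where nothing has changed. We require that $\pi$ send unit balls into balls of radius $D$ and that preimages of unit balls have volume at most $D$. We also require the total size to be at most $D$ times the volume of the unit neighborhood of the changed set. In our examples $\pi$ sends a new point to a nearby point of the surface along which it was attached.

\begin{define}
A modification is {\em gentle} if the following hold.
\begin{itemize}
\item[(G1)] On a subset of $O'$, the {\em retained} part, $\pi$ is an embedding with $g' \leq g$ and $R' \geq R$. At any other point $x$ we have $R' \geq 6\tau$ and $R' \geq \min(10, m) - \tau^2$, where $m$ is the infimum of $R$ on $B(\pi(x),D)$.
\item[(G2)] Each changed point of $O$ is within distance $D$ of a point with $R \geq 6\tau$, or of a ball of radius $1/D$ none of which is retained.
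\end{itemize}
\end{define}

The {\em loss} of a gentle modification is the measure $f\,dV - \pi_*(f(R')\,dV')$. It is nonnegative by (G1). The flow and gentle modifications both preserve the condition $R \geq -12\tau$.

\section{Tracking the moves}
\label{Sec:Tracking}

Here we turn a sequence of moves into a short description. A {\em scheme} for a graph consists of a planar spanning subgraph, an ordering of the remaining edges, and for each of these a path joining its ends which uses only the planar subgraph and earlier edges. The {\em length} of the scheme is the number of vertices plus the total length of the paths.

\begin{lemma}
\label{Lem:Scheme}
For each $D$ there is a $C$ so that at most $C^n$ graphs of degree at most $D$ have a scheme of length at most $n$.
\end{lemma}

\begin{proof}
Number the edge ends at each vertex. Record the planar subgraph, with the numbers of its edge ends. At one end of each remaining edge record its two numbers and its path, written as the list of numbers by which the path leaves successive vertices. By Tutte's theorem all this takes $O(n)$ bits. To decode, repeatedly insert any edge whose path can be followed.
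\end{proof}

A {\em net} in a $D$-bounded orbifold consists of black points and red points. The black points form a maximal $1$-separated set. The red points lie on the cores: at least three on each, consecutive ones at most one apart, and boundedly many per unit length. The {\em net graph} joins points at distance at most three. It has bounded degree, and net points at distance $\rho$ are joined by a path of length at most $\rho+1$.

\begin{theorem}
\label{Thm:Tracking}
Suppose $O_0$ has no cores and is reduced to the empty orbifold by $D$-moves of total size $n$. Then a net graph of $O_0$ is a subgraph of a graph $H$ of degree at most $C$ having a scheme of length at most $Cn$. Here $C$ depends only on $D$.
\end{theorem}

\begin{proof}
Let move $j$ take $O_j$ to $O_{j+1}$. As time passes the cores sweep out a compact surface $S$. It is a product except that each football cut adds a band, and that cores are sometimes created, erased, or deleted. Let $S_j$ be the part of $S$ up to and including $O_j$. Let $I_j$ be the bipartite graph whose vertices are the components of $O_j$ and of $S_j$, and whose edges are the cores of $O_j$.

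\begin{claim}
Each $I_j$ is a forest, and $S$ is planar.
\end{claim}

We use induction and Lemma~\ref{Lem:Separate}. A cut along a sphere or torus splits a vertex of $I_j$ in two, and perhaps adds two leaves. Deletions and erasures remove edges. A football meeting one core twice splits both that core and its component of $O_j$. So $I_{j+1}$ is a forest, and the band divides one boundary circle of $S_j$ into two. A football meeting two cores does not separate. These cores lie in different components of $S_j$, as $I_j$ is a forest. The band joins those components, and two adjacent edges of $I_j$ are folded together. This proves the claim.

Choose nets $V_j$, with graphs $G_j$, so that $V_{j+1}$ differs from $V_j$ only at bounded distance from move $j$. Unless the move is a deletion, give each point of $V_j$ that disappears a nearby {\em parent} in $V_{j+1}$. A surviving point is its own parent. On cores which are not erased choose the parents of red points to be red, respecting the order along $S$. For each cut choose also a {\em crossing edge}, joining two points of $V_{j+1}$, one near each cap. For a football take both points red, so that this edge runs across the band.

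Let $L_j$ be the set of points of $V_j \cup V_{j+1}$ within a large bounded distance of move $j$. Put $L_{-1} = V_0$. The graph $H$ has a vertex $(v,j)$, at {\em level} $j$, for each $v \in L_j$. Successive copies of $v$ are joined by {\em vertical} edges. At level $j$ we include the edges of $G_j$ and of $G_{j+1}$ having both ends in $L_j$, the edges to parents, and the crossing edge. Then $H$ has bounded degree and $O(n)$ vertices. Level $-1$ is $G_0$.

Let $W \subset H$ consist of the edges between consecutive red points, the vertical and parent edges between red points, and the crossing edges of footballs. This is a minor of a graph drawn on $S$, so it is planar. We build $H$ starting from $W$ and all the vertices. Each new edge will either come with a path or be a {\em bridge}, joining two components of what has been built so far. The union of $W$ and the bridges is then the planar subgraph of our scheme.

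Treat the levels in decreasing order. At level $j$ first add the missing vertical edges going up from it. These are bridges, as their lower ends are isolated.

Next add the edges $uv$ of $G_{j+1}$. Such an edge persists until the next level containing both $u$ and $v$. Its path goes vertically to that level, across, and back. Any one vertical edge is used in boundedly many such paths, so over all levels they have total length $O(n)$.

Next add the parent edges of black points, which are again bridges. At this moment vertices belonging to different components of $I_{j+1}$ have not been connected. Since $I_j$ is a forest, the following are therefore bridges:
\begin{itemize}
\item for a cut along a sphere or torus, the crossing edge;
\item for an erasure, the parent edge of one point on the erased core;
\item for a deletion, a minimal set of edges connecting the black points and red cycles of the deleted component.
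\end{itemize}
After an erasure add the other parent edges in order along the core, starting and ending at the teardrop if there is one. Each closes a cycle of bounded length. So does the crossing edge of the teardrop, by way of the old red edge there.

There remain edges of $G_j$. In a deleted component these close cycles of bounded length. Elsewhere the parents of their ends are joined by a path of bounded length, using $G_{j+1}$ and the crossing edge. So each has a bounded path, and the scheme has length $O(n)$.
\end{proof}

\section{Capping off}
\label{Sec:Capping}

We need two kinds of cap with controlled scalar curvature.

A {\em torus neck} of scale $\ell$ and accuracy $\omega$ is an embedded $T^2 \times [-2,2]$, missing the cores, on which $\ell^{-2}g$ is $\omega$-close in $C^2$ to a flat product $\gamma + dt^2$. It comes with a slope of $\gamma$-length one.

\begin{lemma}
\label{Lem:TorusCap}
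For each $j \geq 1$ there are $\omega_j, c_j > 0$ with the following property. Cut a torus neck of scale $\ell$ and accuracy $\omega_j$ along its middle. Then either half can be closed off by a solid torus whose meridian is the given slope and whose core has order $j$. The part $|t| \leq 1/2$ is removed. At each changed or new point, either $g' \leq g$ and $R' \geq R$, or else $R' \geq c_j\ell^{-2}$. The solid torus has curvature $O(\ell^{-2})$, and its universal cover is uniformly bilipschitz to the product of a line and a disk of radius $\ell$.
\end{lemma}

\begin{proof}
Take $\ell = 1$ and shift $t$ so that the part to be left alone is $t \leq 0$. On $0 < t \leq 1/10$ let $\phi = \beta e^{-1/t}$, where $\beta>0$ is small depending on $j$. Here $\phi'' \geq 80\phi' \geq 8000\phi$. For $\omega_j$ small the metric $e^{-2\phi}g$ has scalar curvature
$$e^{2\phi}(R + 4\Delta\phi - 2|\nabla\phi|^2) \geq R + \phi''.$$
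On $[1/20, 1/10]$ the term $\phi''$ is definite. So, for smaller $\omega_j$, we may interpolate there from $g$ to the product while keeping definite positive scalar curvature.

The metric now has the form $ds^2 + a^2d\theta^2 + b^2dz^2$, with $\theta$ running along the slope. With $p = -a'/a$ and $q = -b'/b$ its scalar curvature is $2(p' + q' - p^2 - pq - q^2)$. At present $p = q = O(\beta)$. Over a unit interval decrease $q$ to zero, keeping $(p+q)'$ positive and of order $\beta$. The scalar curvature stays positive and $|a'| < 2\pi/j$. From then on hold $b$ constant. Continue $a$ as a strictly concave function which reaches zero, as a sine function, with slope $-2\pi/j$.
\end{proof}

We now fix $k$. The torus at a very small distance $\rho$ from a core, with its meridian, lies in a torus neck of scale $2\pi\rho/k$ and accuracy $O(1/k)$. Take $k$ large enough that this is less than $\omega_1$. So Lemma~\ref{Lem:TorusCap}, with $j=1$, can be used to erase any core. Section~\ref{Sec:Filling} imposes one more absolute lower bound on $k$.

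For the second kind of cap, recall that a {\em warped cylinder} $v^2dt^2 + \gamma$ over a surface with Gauss curvature $\kappa$ has scalar curvature $2(\kappa - \Delta v/v)$.

\begin{lemma}
\label{Lem:SphereCap}
For each $K$ there is a $K'$ with the following property. Let $(\Sigma,\gamma)$ be a $K$-bounded sphere or football, with the first ten derivatives of $\kappa$ and of $\log v$ bounded by $K$. Suppose the warped cylinder has $R \geq m$, and let $\theta>0$. Then the half-cylinder can be closed off by a $K'$-bounded cap with $R \geq \min(m,10) - \theta$. The diameter of the cap is bounded in terms of $K$, $\theta$, and the area of $\Sigma$.
\end{lemma}

What matters is that $K'$ does not depend on the area.

\begin{proof}
Let $(\gamma_s, v_s)$, for $s \in [0,1]$, be a smooth path of such pairs, constant near its ends. As $L \to \infty$ the metric $L^2v_s^2ds^2 + \gamma_s$ becomes locally as close as we like to the warped cylinders of the path. So it suffices to find a path, with $R \geq \min(m,10)$ and geometry bounded in terms of $K$, ending at a small round sphere or football with $v = 1$. A smoothed hemisphere then finishes the cap. For a football we work equivariantly in its $k$-fold cover.

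The first eigenvalue of $-\Delta + \kappa$ is at least $m/2$, since $v$ is a positive supersolution. Move $v$ linearly to the first eigenfunction. Now let $\gamma$ evolve by two-dimensional Ricci flow, with $v$ always the first eigenfunction. The eigenvalue does not decrease~\cite{Cao}.

To bound the geometry we use the theorem of Andrews and Bryan~\cite{AnB}. For a sphere of area $A$ and a constant $b>0$, consider the inequality
$$I(a)^2 \geq 4\pi\,\frac{\sinh(ba)\sinh(b(A-a))}{b\sinh(bA)}$$
for the isoperimetric profile $I$. The right side comes from the Rosenau solution. They show that the inequality is preserved by Ricci flow and implies $\kappa \leq 4\pi b\coth(bA)$. For $a \leq A/2$ the right side is at most $(2\pi/b)(1 - e^{-2ba})$, while initially $I(a)^2 \geq 4\pi a - Ca^2$ for $a \leq c$ and $I(a)$ is definite otherwise. So the inequality holds with $b$ depending only on $K$. The minimum of $\kappa$ does not decrease. Thus $\gamma$ has bounded geometry until its area reaches any fixed $A_0$. The Harnack and Schauder estimates bound the derivatives of $\log v$.

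Take $A_0$ small in terms of $K$. Then $\kappa$ is at most about $4\pi/A$ at the end of the flow. By Gauss--Bonnet and derivative estimates the final surface is nearly round. Move it linearly to a round one, and $v$ to a constant, with $R \geq 10$. The bound on $L$ follows by compactness.
\end{proof}

\section{Perelman's theorem}
\label{Sec:Perelman}

We use the flow with surgery of~\cite{BBM}, in which surgery precedes the singularity. It has parameters $r, \delta, h, \Theta$. One flows until $\sup R = \Theta$, cuts along a maximal disjoint family of strong $\delta$-necks of radius about $h$, attaches standard caps, and discards the components covered by canonical neighborhoods. We take a standard cap on which $R$ is at least its minimum on the neck. Our normalization of the flow changes lengths and times by factors less than two, and we absorb these into the constants.

For $\Lambda \geq 1$ and constants $r_\Lambda$, $C_\Lambda$, consider this property of a metric:
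\begin{itemize}
\item[$(P_\Lambda)$] Suppose $\rho \leq r_\Lambda$, that $|\Rm| \leq \rho^{-2}$ on $B(x,\rho)$, and that $\vol B(x,\rho) \geq \rho^3/k$. Then on $B(x,\Lambda\rho)$ we have $\rho^2|\Rm| + \rho^3|\nabla\Rm| \leq C_\Lambda$, and all sectional curvatures are at least $-(\Lambda\rho)^{-2}$.
\end{itemize}

\begin{theorem}[Perelman~\cite{Per}; see~\cite{BBM, Bam}]
\label{Thm:Perelman}
There are constants $r_\Lambda$, $C_\Lambda$, depending only on the integer $\Lambda$ and on $k$, as follows. Given $K$ and $\Lambda_0$ there are surgery parameters so that every flow with surgery on $[0,t] \subset [0,1]$, starting at a complete $K$-bounded oriented three-manifold, has these properties.
\begin{enumerate}
\item The Hamilton--Ivey pinching holds, and points with $R \geq r^{-2}$ have canonical neighborhoods.
\item A point with $R = h^{-2}$, in the middle of a chain of canonical necks of a certain fixed length, is the center of a strong $\delta$-neck.
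\item If $t=1$ then the final metric satisfies $(P_\Lambda)$ for all $\Lambda \leq \Lambda_0$.
\end{enumerate}
One may take $r$ as small as desired, and ask for greater accuracy in (1) and (2) than the construction needs.
\end{theorem}

Part (1) is Propositions B and C of~\cite{BBM}. Part (2) is what the proof of~\cite[Lemma~4.3]{Per} shows; see~\cite[Section~6]{BBM}. The upper bounds in (3) are~\cite[6.3, 6.8]{Per}, proved for noncompact flows in~\cite[Section~3.1]{Bam}. The lower bound then follows from pinching. It is essential that $r_\Lambda$ and $C_\Lambda$ do not depend on $K$.

Parts (1) and (2) imply that each surgery lowers $\sup R$ to at most $\Theta/2$~\cite[Proposition~A]{BBM}. So the surgery times are a definite amount apart. The construction can be made equivariant; see~\cite{DL} and~\cite[Section~11]{BBM}, and~\cite{KL, Hua} for the language of orbifolds. In our quotients the cross-section of a neck is a sphere or a football.

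Our orbifolds need not be quotients of manifolds. But it is enough that they look like quotients on large balls.

\begin{theorem}
\label{Thm:Flow}
Given $K$ and $\Lambda_0$ there is an $A$, independent of $\tau$, with the following property. Let $O$ be admissible and $K$-bounded, with no teardrop having area and diameter at most $A$. Then the flow with surgery exists on $O$ for time one. It has boundedly many surgery times, and its slices are uniformly bounded. Each surgery is a gentle modification. The final metric satisfies $(P_\Lambda)$ for $\Lambda \leq \Lambda_0$, with constants still independent of $K$.
\end{theorem}

\begin{proof}
Run the same procedure on $O$. The smooth flow exists on any closed orbifold. To perform a surgery we need only (1) and (2), in the form they take in the quotient of a manifold. While these hold, the curvature and the number of surgery times are bounded. So unit balls also keep a definite volume.

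Weaken the constants in (1), (2), and (3) slightly. Suppose that one of them fails for a sequence of orbifolds with $A \to \infty$. Stop each flow in the first interval between surgeries where there is a failure, and base it at a point of failure. A subsequence converges to a complete flow with surgery. Each of the three statements concerns a bounded region of space-time, so the unweakened statement fails in the limit.

The initial orbifold of the limit contains no teardrop, as one would persist in the approximations. Hence it has no bad two-suborbifold. A compact orientable three-orbifold with no bad two-suborbifold is covered by a manifold~\cite{BLP}. Applying this to an exhaustion, the local groups of the limit inject into its fundamental group. So its universal cover is a manifold. The flow and its surgeries lift, contradicting Theorem~\ref{Thm:Perelman}.

A discarded component is covered by canonical neighborhoods. Further cuts along necks therefore divide it into pieces of bounded diameter, which we delete. So each surgery is a modification. It is gentle because $R \geq 10$ at all changed and new points, once $r$ is small.
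\end{proof}

\section{Inflating}
\label{Sec:Inflating}

We now restore a universal bound on the geometry.

\begin{theorem}
\label{Thm:Inflate}
There are $\Lambda_0$ and $K_0$, depending only on $k$, with the following property. Let $O$ be admissible and $K$-bounded, with $R \geq -1$, and satisfy $(P_\Lambda)$ for $\Lambda \leq \Lambda_0$. Then four gentle modifications make $O$ $K_0$-bounded. Only the constant $D$ of the modifications depends on $K$.
\end{theorem}

\begin{proof}
We use finitely many $\Lambda$, and choose $\Lambda_0$ at the end. No constant below depends on $K$. Let $s(x)$ be the largest $\rho \leq 1$ such that $|\Rm| \leq \rho^{-2}$ on $B(x,\rho)$ and such that $\vol B(z,\rho') \geq \rho'^3/k$ whenever $d(x,z) + \rho' \leq \rho$. The function $s$ is $1$-Lipschitz. From $(P_{2\Lambda})$ and volume comparison,
\begin{equation}
\label{Eq:Compare}
\rho \leq \min(s(z), r_{2\Lambda}) \ \text{ and }\ d(x,z) \leq \Lambda\rho \quad\text{imply}\quad s(x) \geq c(\Lambda)\rho.
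\end{equation}
Let $d_s$ be the distance of the metric $s^{-2}g$.

\begin{claim}
There are $D_0$ and $s_1$ so that, if $s = s(x) \leq s_1$, the ball $B(x, D_0s)$ contains one of the following:
\begin{enumerate}
\item a whole component of $O$;
\item a {\em positive ball}, of radius $s/D_0$, on which $R \geq 1/(D_0s^2)$;
\item a torus neck of accuracy $\omega_k$, scale at least $s/D_0$, and intrinsic diameter at most $D_0s$, whose slope is a shortest curve of the torus.
\end{enumerate}
\end{claim}

If not, take counterexamples with $s \to 0$ and $D_0, \Lambda_0 \to \infty$, and rescale so that $s = 1$. By $(P_\Lambda)$ a subsequence converges in $C^2$ to a complete orbifold of nonnegative sectional curvature. As (1) and (2) fail, it is noncompact and flat. Write it as $\RR^3/\Gamma$. If $\Gamma$ is finite then it is trivial or $\ZZ/k$, and this contradicts the maximality of $s$. So $\Gamma$ acts cocompactly on a line or a plane. All its nontrivial rotations have order $k \geq 7$. In the case of a plane, an end of the quotient is thus a flat product $T^2 \times [0,\infty)$. In the case of a line, $\Gamma$ consists of screw motions. The torus at distance $\rho$ from the line is flat, has principal curvatures $0$ and $1/\rho$, and has a shortest curve of length $O(\sqrt\rho)$. In both cases (3) holds. This proves the claim. We remain free to decrease $s_1$.

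The first modification deletes the components of type (1). For the second, take a maximal disjoint family of necks of type (3). Cut them and cap both sides using Lemma~\ref{Lem:TorusCap} with $j = k$. This is gentle for $s_1$ small. By (\ref{Eq:Compare}), necks which meet have comparable scales. Extend $s$ over the caps, keeping it uniformly Lipschitz and comparable to its values on the neck. The geometry is still bounded at scale $s$. Each cap contains a positive ball, after increasing $D_0$. So every point with $s \leq s_1$ is now at bounded $d_s$-distance from a positive ball.

The third modification spreads the positivity. Let $0 \leq \beta \leq 1$ be supported in positive balls, with $|\nabla\beta| \leq C/s$. Arrange that every point with $s \leq s_1$ is at bounded $d_s$-distance from a ball of radius $cs$ where $\beta = 1$. After smoothing $s$ slightly, solve
$$s^2\Delta\psi = \psi - \beta.$$
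Then $0 \leq \psi \leq 1$, and $\psi$ is bounded in $C^2$ at scale $s$. The Harnack inequality gives $\psi \geq c_0 > 0$ where $s \leq s_1$. Away from the support of $\beta$, a local barrier shows that $\psi$ decays exponentially in $d_s$. Let $\phi = \chi(\psi)$, where $\chi$ is convex, zero on $[0,c_0/2]$, and positive beyond. Then $\phi$ is supported at bounded $d_s$-distance from the positive balls, and off these balls $s^2\Delta\phi \geq \chi'(\psi)\psi \geq \phi$.

For a small definite $b$ replace $g$ by $(1 - b\phi)^4g$. The new scalar curvature is
$$(1-b\phi)^{-5}\big(8b\Delta\phi + (1-b\phi)R\big).$$
Off the positive balls this is at least $R + 3b\phi/s^2$, since $R \geq -1$ and $s \leq 1$. On them it is at least $R/2$. Neither $b$ nor $c_0$ depends on $s_1$. So for $s_1$ small this modification is gentle, and afterwards
\begin{equation}
\label{Eq:Positive}
R \geq c_*/s^2 \quad\text{where } s \leq s_1,
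\end{equation}
for a definite $c_*$.

The fourth modification inflates. Take $\theta$ small compared to $c_*$, and then $s_2$ much smaller than $s_1$. On the original orbifold put $s' = \min(s,s_2)$ and
$$\sigma(x) = \max_z s'(z)e^{-\theta d_s(x,z)}.$$
So $s' \leq \sigma \leq s_2$, and $\log\sigma$ is $\theta$-Lipschitz for $d_s$.

\begin{claim}
We have $\sigma \leq C(\theta)s'$.
\end{claim}

Let $z$ attain the maximum, and follow a $d_s$-geodesic from $z$ to $x$. By maximality, at time $t>0$ we have $s = s' \leq s'(z)e^{-\theta t}$. Integrating gives $d(x,z) \leq s'(z)/\theta$. Now (\ref{Eq:Compare}) gives $s(x) \geq c(\theta)s'(z) \geq c(\theta)\sigma(x)$, proving the claim.

The function $\log\sigma$ varies by $O(\theta)$ on each neck, so it extends over the caps. Smooth $\log(s_2/\sigma)$ with a partition of unity at scale $s$. This gives a function $U$, comparable to $s_2/s'$ and equal to one where $s \geq Cs_2$, with
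$$s|\nabla\log U| + s^2|\nabla^2\log U| \leq C\theta.$$
The last $C$ does not depend on $\theta$. By (\ref{Eq:Positive}), wherever the metric $U^2g$ differs from $g$ its scalar curvature is
$$U^{-2}\big(R - 4\Delta\log U - 2|\nabla\log U|^2\big) \geq \frac{c_*}{2(Us)^2} \geq \frac{c(\theta)}{s_2^2} \geq 10.$$
So this too is gentle. The new metric has bounded geometry at scale $Us \geq c(\theta)s_2$. This determines $K_0$.
\end{proof}

\section{Removing teardrops}
\label{Sec:Teardrops}

Next we arrange the hypothesis of Theorem~\ref{Thm:Flow}. Note the order of the quantifiers.

\begin{theorem}
\label{Thm:Teardrops}
For each $K$ there is a $K'$ so that, for each $A$ and all sufficiently small $\tau$, the following holds. Let $O$ be admissible and $K$-bounded, with $R \geq -12\tau$. Two short flows and three gentle modifications turn $O$ into a $K'$-bounded orbifold with no teardrop having area and diameter at most $A$. The first of these five stages is a flow of definite duration.
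\end{theorem}

\begin{proof}
In this proof {\em uniform} means depending on $K$ only. Flow for a uniform short time, so that all derivatives of curvature are uniformly bounded. Let $A'$ be a large uniform multiple of $A$.

For a two-cycle $\Sigma$ let $i(\Sigma)$ be the vector of its intersection numbers with the cores, modulo two. Choose a maximal family of disjoint stable minimal teardrops and footballs, each of area at most $A'$, whose vectors are linearly independent. Regard the cores as vertices, the footballs as edges, and the teardrops as roots. Independence says that we have a forest with at most one root in each tree.

\begin{claim}
Cut $O$ open along the family. If an integral cycle in the result has area at most $A'$, then its vector lies in the span of the family.
\end{claim}

Suppose not, and minimize area in its homology class. The boundary is minimal, so it is a barrier. The minimizer is smooth away from the cores. Near a core it lifts to a sum of boundaries of $\ZZ/k$-invariant sets, each minimizing among invariant competitors. These minimize among all competitors, because the union of the translates of a minimizing set is minimizing. So the lift is smooth, and orthogonal to the axis.

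Thus some component $\Sigma$ is a two-sided stable minimal surface whose vector is not in the span. It lies in the interior and meets a core. Stability and Gauss--Bonnet give
$$2\pi\chi^{\rm orb}(\Sigma) \geq \tfrac12\int_\Sigma R \geq -6\tau A'.$$
For small $\tau$ this forces $\chi^{\rm orb}(\Sigma) \geq 0$. As $k \geq 7$, the surface is a teardrop or a football. This contradicts maximality and proves the claim.

The surfaces in the family have uniformly bounded second fundamental form~\cite{Scho}, and so have diameter bounded in terms of $A'$. Distinct sheets are separated by a distance depending on $A'$. For otherwise, in a limit, two surfaces are parallel or one doubly covers a one-sided surface, and either contradicts independence.

\begin{claim}
For small $\tau$ we have $R \geq 10\tau$ on these surfaces.
\end{claim}

If not, let $\tau \to 0$. The short flows converge to a complete Ricci flow with $R \geq 0$, and with $R = 0$ at a point of the last slice. By (\ref{Eq:Scalar}) and the strong maximum principle it is flat. But a flat orbifold contains no closed minimal surface with $\chi^{\rm orb} > 0$. This proves the claim.

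Let $v$ be the first eigenfunction of the Jacobi operator on such a surface $(\Sigma,\gamma)$. The derivatives of $\log v$ are uniformly bounded. By stability and the Gauss equation, the warped cylinder $v^2dt^2 + \gamma$ has scalar curvature at least $R|_\Sigma$. The first modification inserts a long piece of this cylinder at each $\Sigma$.

The ends of the cylinder and $\Sigma$ are all minimal, so the creases can be smoothed. In detail, perturb the cylinder slightly to make its ends strictly mean convex. Then~\cite[Theorem~5]{BMN} changes it, in an arbitrarily thin collar, to match the smooth continuation of $g$. The change is small in $C^0$, and the scalar curvature is at least the smaller of the two given ones, less an arbitrarily small error. So the modification is gentle.

The curvature at the creases is bounded, but not uniformly. However, interpolating over a collar of small uniform width instead gives a metric of uniformly bounded geometry, as $C^0$-close to ours as we like. Simon's theorem~\cite{Sim} says that Ricci--DeTurck flow from a metric so close to such a background exists for a uniform time, stays close to it, and gains uniform bounds on all derivatives. So after a second short flow the geometry is uniformly bounded again.

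If the cylinders are long enough then near their middles this flow is as close as we like to the flow on $\Sigma \times S^1$. That flow is invariant under rotations and reflections of $S^1$, so it consists of warped cylinders, and it has $R \geq 10\tau$. The second modification is a tiny perturbation making each middle an exact warped cylinder.

For the third, erase all cores in rooted trees, using Lemma~\ref{Lem:TorusCap} at a small uniform radius. In Fermi coordinates this keeps the middles warped cylinders, now over spheres and footballs. Cut each middle and cap both sides using Lemma~\ref{Lem:SphereCap}, with $\theta = \tau^2$. This is gentle, and the result is $K'$-bounded with $K'$ uniform. To realize it by moves, first cut the footballs, which merges each tree to one core. Then use the teardrop variant of erasure once for each root, and finally deform.

Suppose the result has a teardrop of area and diameter at most $A$. If it met a cap it would lie in the ball formed by that cap and a long half-cylinder, which is absurd. So it misses the caps. Undoing the erasures and the second flow, and collapsing the cylinders, gives a uniformly Lipschitz map to the cut-open orbifold. The image of the teardrop is a cycle of area at most $A'$. It meets the cores of some unrooted tree an odd number of times in total. No vector in the span does this, contradicting the first claim.
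\end{proof}

\section{Flowing everywhere}
\label{Sec:Everywhere}

We fix more constants. Take $\Lambda_0$ and $K_0$ from Theorem~\ref{Thm:Inflate}. Take $K_1 \geq 8K_0$ large enough for Lemma~\ref{Lem:Filling}; it depends only on $k$ and $K_0$. Apply Theorem~\ref{Thm:Teardrops} to $K_1$ to get $K'$. Apply Theorem~\ref{Thm:Flow} to $K'$ and $\Lambda_0$ to get $A$. Finally fix $\tau$ as in Theorem~\ref{Thm:Teardrops}.

\begin{define}
A {\em state} is an admissible $K_1$-bounded orbifold with $R \geq -12\tau$. Its {\em energy} is
$$\Psi = \int (f + \eps e)\,dV, \qquad e = |E|^2 + |\nabla E|^2 + |\nabla^2E|^2.$$
\end{define}

The constant $\eps>0$ is chosen later; nothing in this section depends on it.

A {\em round} applies Theorems~\ref{Thm:Teardrops}, \ref{Thm:Flow}, and~\ref{Thm:Inflate}, in that order. It takes a state to a $K_0$-bounded state. Given a state $(O,g)$, perform $\lceil 1/\tau \rceil$ rounds and then flow for a short definite time. Call this the {\em long round}. It has boundedly many stages, each a smooth flow or a gentle modification. It ends at a $2K_0$-bounded state $(\hat O, \hat g)$, whose density $\hat e$ is bounded.

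Composing the maps $\pi$ projects every stage to $O$. So we may speak of the points {\em over} a subset of $O$. Push all the losses forward to $O$ and let the measure $\nu$ be their sum.

\begin{lemma}
\label{Lem:Long}
There are $C_1$, $D_1$, and $c^*>0$ so that the following hold for every state and every $x \in O$.
\begin{enumerate}
\item The integral of $\hat e$ over $B(x,1)$ is at most $C_1\nu(B(x,D_1))$.
\item Suppose $\nu(B(x,D_1)) + \int_{B(x,D_1)} e \leq c^*$. Then no modification changes anything over $B(x,2)$, and $|E| \leq 1$ there throughout. Also $\vol B(x,1) \geq 1/(4K_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin by showing that nearly hyperbolic regions persist.

\begin{claim}
For all $\rho, \theta>0$ there are $\rho', \theta'>0$ as follows. Suppose $\nu(B(x,\rho')) \leq \theta'$, and that $|E| \leq \theta'$ over $B(x,\rho')$ at the start of some stage. Then from that time on nothing over $B(x,\rho)$ is modified, and $|E| \leq \theta$ there.
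\end{claim}

As there are boundedly many stages it suffices to treat one. During a flow, $\partial_t|E|^2 \leq \Delta|E|^2 + C|E|^2$ and $|E|$ is bounded, so the maximum principle applies. Now suppose a modification changes a point over $B(x,\rho)$. There is no point with $R \geq 6\tau$ nearby. So by (G2) a nearby ball of definite radius, on which $f$ is about one, is not retained. This is a definite loss, which is excluded. The claim follows.

Part (2) is now immediate. The Sobolev inequality makes $|E|$ small at the start, so the metric near $x$ hardly changes, and it ends $2K_0$-bounded.

In (1) the integral is bounded. So we may assume that $\nu$ is as small as we like on as large a ball as we like. Consider a limit of such first stages. It has no loss, so $yE = 0$. Thus $R = -6\tau$ wherever $R < 6\tau$, and that set is open and closed. Hence, at the end of the first stage, on a very large ball either $|E|$ is very small or $R \geq 5\tau$.

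In the first case apply the claim. The last stage is a flow with $y$ near one, and $E$ satisfies a linear heat equation. Interior estimates bound the final $H^2$ norm of $E$ by its space-time $L^2$ norm. So (\ref{Eq:Loss}) gives (1).

In the second case we show that no point of $\hat O$ lies over $B(x,1)$. By (\ref{Eq:Scalar}) and the maximum principle, a lower bound $m$ for $R$ over a large ball improves according to $m' = \frac23m^2 + 4\tau m$. This holds up to any prescribed error, on a ball smaller by a bounded amount. The surgeries of Theorem~\ref{Thm:Flow} preserve $m$. While $m \leq 10$, each of the other seven modifications in a round costs at most $\tau^2$, which the term $4\tau m$ repays. So $1/m$ falls by at least $1/2$ in each round, until $m \geq 2$. This takes fewer than $1/(2\tau)$ rounds. In the next unit of flow $m$ exceeds the bound on the curvature. So no points remain.
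\end{proof}

\section{Relaxing}
\label{Sec:Relaxing}

Call a state {\em $\eta$-stable} if no other state, agreeing with it outside a unit ball and $2$-bilipschitz to it, has energy lower by $\eta$ or more. We show that in a stable state $E$ decays away from the places where it is large.

Let $a(x)$ be the $H^2$ norm of $E$ on $B(x,1)$. Call $x$ {\em $\alpha_0$-tame} if $a(x) \leq \alpha_0$ and $\vol B(x,1) \geq 1/(4K_0)$. For a function $\phi$, let $M\phi(x)$ be the average of $\phi\circ\exp_x$ over the unit ball of the tangent space. Then $M$ fixes constants and, by Liouville's theorem, preserves integrals.

\begin{lemma}
\label{Lem:Relax}
There is an $n$ with the following property. For every small enough $\eps$ there is an $\alpha_0 \in (0,1)$, and then for every $\delta>0$ there is an $\eta>0$, so that if a state is $\eta$-stable and all points of $B(x,3n)$ are $\alpha_0$-tame, then
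$$a(x) \leq \delta + \tfrac14\big(M^na(x) + M^{2n}a(x)\big).$$
\end{lemma}

\begin{proof}
Fix a large $n$, and suppose the statement fails for some $\eps$. Then there are counterexamples $(g_i,x_i)$ with $\alpha_i = a(x_i) \to 0$ and $\eta_i = o(\alpha_i^2)$. The balls $B(x_i,3n)$ converge to a ball of constant curvature $-\tau$. The kernel of $M^{2n}$ has definite density on $B(x_i,n+4)$. So $E_i/\alpha_i$ is bounded in $H^2(B(x_i,n+3))$, in terms of $n$. Pass to a weak limit $F$, and put $w = \tr F$. The Bianchi identity gives $\operatorname{div}F = \frac12\nabla w$.

On a small chart we may write $g_i = g_0 + \alpha_ih_i$, with $g_0$ of constant curvature $-\tau$ and $h_i$ bounded in $H^4$. Indeed, $E$ determines the curvature, so normal coordinates give such a bound in $C^0$. Replace them by the harmonic map to $g_0$ with the same boundary values. Then $h_i$ is bounded in $L^2$ and satisfies an elliptic system with right side $E_i/\alpha_i$, and interior estimates apply. Let $h$ be a weak limit. So $F = E'h$, where $E'$ is the linearization of $E$.

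The gradient of $\int f\,dV$ is $-f'\Ric + \nabla^2f' - (\Delta f')g + \frac12fg$, which vanishes at $g_0$. Its linearization is $1/(24\tau^2)$ times
$$G(F) = 6\tau F + \nabla^2w - (\Delta w + \tau w)g_0.$$
Let $q$ be the quadratic term in the expansion of $\Psi$ on the chart. It is the sum of $\eps\|E'h\|_{H^2}^2$ and a form involving at most two derivatives of $h$. Tameness leaves room for small perturbations to be states. So stability gives
\begin{equation}
\label{Eq:Stable}
q(h_i + \zeta_i) \geq q(h_i) - o(1)
\end{equation}
for any compactly supported $\zeta_i$ bounded in $H^4$.

\begin{claim}
The convergence to $F$ is locally strong in $H^2$.
\end{claim}

Take $\zeta_i = \chi(h - h_i)$ for a cutoff $0 \leq \chi \leq 1$. Put $F_i = E'(h_i - h)$. All terms of lower order converge, so (\ref{Eq:Stable}) becomes
$$\eps\int\big(1 - (1-\chi)^2\big)|\nabla^2F_i|^2 \leq o(1).$$
This proves the claim. Writing $a_F$ for the local $H^2$ norm of $F$, we get
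\begin{equation}
\label{Eq:Normal}
a_F(x) = 1, \qquad M^na_F(x) \leq 4.
\end{equation}

\begin{claim}
All derivatives of $F$ are locally bounded, independently of $\eps$.
\end{claim}

Taking $\zeta_i$ fixed in (\ref{Eq:Stable}) gives, for every compactly supported $\zeta$,
$$\langle G(F),\zeta\rangle_{L^2} + 48\tau^2\eps\,\langle F, E'\zeta\rangle_{H^2} = 0.$$
This equation is invariant under the local isometries of $g_0$. Averaging over those near the identity, we may assume $F$ is smooth. Take $\zeta = \phi F$ with $\phi = \chi^4$. Integration by parts and the Bianchi identity show that the first term is
$$\int \phi\big(6\tau|F|^2 - \tau w^2 + \tfrac12|\nabla w|^2\big) + \int w\big(\tfrac32\nabla w\cdot\nabla\phi + \langle F,\nabla^2\phi\rangle\big).$$
Here $w^2 \leq 3|F|^2$, and $|\nabla\phi| + |\nabla^2\phi| \leq C\sqrt\phi$. Again by the Bianchi identity, $E'(\phi F)$ is $\frac12\phi\nabla^*\nabla F$ plus contractions of $\nabla\phi$ with $\nabla F$ and terms of order zero. So the second term is at least $c\eps\int\phi|\nabla^3F|^2 - C\eps\|F\|^2_{H^2}$. Altogether
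$$\|F\|_{L^2}^2 + \|\nabla w\|_{L^2}^2 + \eps\|F\|_{H^3}^2 \leq C\big(\|w\|_{L^2}^2 + \eps\|F\|_{H^2}^2\big),$$
with a smaller ball on the left than on the right. For a Killing field $Y$, the left side for $F$ controls the right side for the Lie derivative $L_YF$, which solves the same equation. Iterating proves the claim.

If the lemma fails for arbitrarily small $\eps$, we may thus pass to a second limit. It satisfies (\ref{Eq:Normal}) and $G(F) = 0$. The trace of this equation is $\Delta w = \frac32\tau w$, and the equation expresses $F$ in terms of $w$ and $\nabla^2w$. So $1 \leq C\sup_{B(x,2)}|w|$. By the mean value property $Mw = \mu w$, with $\mu>1$ depending only on $\tau$. For $z \in B(x,2)$ the kernel of $M$ at $z$ is at most a constant times the kernel of $M^5$ at $x$. Since $|w| \leq Ca_F$,
$$|w(z)| = \mu^{4-n}|M^{n-4}w(z)| \leq C\mu^{-n}M^na_F(x) \leq 4C\mu^{-n}.$$
The constants in this paragraph do not depend on $n$. For large $n$ we have a contradiction.
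\end{proof}

\begin{corollary}
\label{Cor:Decay}
In an $\eta$-stable state, let $B$ contain all points which are not $\alpha_0$-tame. Let $U_j$ be the $j$-neighborhood of $B$. Then for $j \geq 3n$
$$\int_{O \smallsetminus U_j}(a - 2\delta)_+ \leq 2^{2 - j/3n}\vol(U_{3n}).$$
\end{corollary}

\begin{proof}
Redefine $a$ to be zero on $B$. Let $P = (M^n + M^{2n})/2$ and let $\phi$ be the indicator function of $U_{3n}$. Then $a \leq \delta + \phi + \frac12Pa$ everywhere, so $a \leq 2\delta + \sum 2^{-i}P^i\phi$. The function $P^i\phi$ has integral $\vol(U_{3n})$ and vanishes outside $U_{3n(i+1)}$.
\end{proof}

\section{Splicing}
\label{Sec:Splicing}

Given a state, perform a long round. Call $x \in O$ {\em active} if
$$\nu(B(x,D_1)) + \int_{B(x,D_1)}e > \min(c^*, \alpha_0^2).$$
By Lemma~\ref{Lem:Long}, all other points are $\alpha_0$-tame and their neighborhoods evolve by the smooth flow.

\begin{lemma}
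\label{Lem:Splice}
Suppose $\eps$, and then $\alpha_0$, are small enough. Then there is an $\eta>0$ as follows. An $\eta$-stable state with an active point can be changed to another state by moves of some total size $m \geq 1$, lowering the energy by at least $\eta m$.
\end{lemma}

\begin{proof}
Let $B$ be the set of active points, $U_j$ its $j$-neighborhood, and $b = \vol(U_1)$. Summing over a maximal $1$-separated subset of $B$ gives
\begin{equation}
\label{Eq:Gain}
\nu(U_{D_1}) + \int_{U_{D_1}}e \geq c(\alpha_0)\,b.
\end{equation}
Take $J$ large. Let $\chi$ be a cutoff equal to one on $U_J$ and zero outside $U_{J+1}$. On $\hat O$ put
$$g' = \chi\hat g + (1-\chi)g.$$
This makes sense since all modifications lie over $B$. Cutting off every stage in the same way realizes $g'$ by moves of total size at most $C\vol(U_{J+2}) \leq C(J)b$.

Let $\bar a(x)$ be the supremum of $a(x)$ during the long round. Let $Y$ be the layer $U_{J+D_1+4} \smallsetminus U_{J-4}$.

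\begin{claim}
Choosing $J$ large, and then $\delta$ and $\eta$ small, makes $b^{-1}\int_Y\bar a$ as small as we like. Also $\bar a \leq C(\alpha_0 + e^{-J})$ on $Y$.
\end{claim}

Off $B$ we have $|E| \leq 1$, and $(\partial_t - \Delta)E$ is a sum of terms linear and quadratic in $E$. Apply the energy estimate for $E$ and its first two derivatives, with weight $e^{-2Ld(x,\cdot)}$ and a cutoff near $B$. For any $L$ and for $x \in Y$ this gives
$$\bar a(x) \leq C_L\int_{O \smallsetminus B}e^{-Ld(x,z)}a(z)\,dz + C_Le^{-Ld(x,B)}.$$
Fix $L$ much larger than the exponential growth rate of volume in a state. As $a \leq \alpha_0$ off $B$, the pointwise bound follows. Now integrate over $Y$. The last term, and the points $z$ outside $U_{2J} \smallsetminus U_{J/2}$, contribute at most $Ce^{-J}b$. By Corollary~\ref{Cor:Decay} the rest contribute at most $(C2^{-J/6n} + C(J)\delta)b$. This proves the claim.

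Where $0<\chi<1$, the difference $\hat g - g = -2\int E\,dt$ is locally $O(\bar a)$ in $H^3$, by parabolic smoothing. In coordinates, second derivatives of the metric enter $R_{ijkl}$ linearly with constant coefficients. So the curvature tensor of $g'$ differs from $\chi\widehat{\Rm} + (1-\chi)\Rm$ by $O(\bar a)$ in $H^2$. Thus $g'$ is a state, for $\alpha_0$ small and $J$ large. Also the energy densities of $g$, $\hat g$, and $g'$ differ there by $O(\bar a)$, locally in $L^1$.

Integrate (\ref{Eq:Loss}) against $\chi$. The term $\int\chi\Delta f = \int(f-1)\Delta\chi$ is $O(\int_Y\bar a)$. Adding the losses of the modifications gives
$$\Psi(g') - \Psi(g) \leq -\nu(U_J) - \eps\int_{U_J}e + \eps\int_{\pi^{-1}U_J}\hat e + C\int_Y\bar a.$$
By Lemma~\ref{Lem:Long} the integral of $\hat e$ is at most $C_2\nu(U_{J+D_1})$, where $C_2$ does not depend on $\eps$, $\alpha_0$, or $J$. The loss in $U_{J+D_1} \smallsetminus U_J$ is $O(\int_Y\bar a)$. Require $\eps C_2 \leq 1/2$. Then (\ref{Eq:Gain}) and the claim show that the energy falls by a definite multiple of $b$. Decrease $\eta$ to finish.
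\end{proof}

\section{Filling}
\label{Sec:Filling}

There remains the case where no point is active.

\begin{lemma}
\label{Lem:Filling}
Suppose $\eps$ and $\alpha_0$ are small enough. Let $O$ be a nonempty state all of whose points are $\alpha_0$-tame. Then some erasure gives another state and lowers the energy by a definite multiple of its size.
\end{lemma}

\begin{proof}
Measure lengths in $\tau g$, whose curvature is close to $-1$. The Margulis lemma gives an absolute $\mu_0>0$ so that two rotations of order at least seven in a Kleinian group, both moving some point at most $\mu_0$, have the same axis. Define $\rho_k$ by $(2\pi/k)\sinh(\rho_k + 1) = \mu_0$. In a hyperbolic orbifold the tubes of radius $\rho_k + 1$ about the cores are then embedded and disjoint.

As $\alpha_0 \to 0$ our orbifold converges locally to hyperbolic ones. So its tubes of radius $\rho_k$ are embedded and disjoint. Patching charts along each core, each tube is locally as $H^4$-close as we like to a hyperbolic tube.

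Let $X$ be a component of the exterior. By Fox's theorem~\cite{Fox} it embeds in $S^3$ as the exterior of a link, perhaps empty. This gives a slope on each boundary torus, and filling all these slopes yields $S^3$.

\begin{claim}
Some such slope has length at most $20$ on the torus of radius $\rho_k$.
\end{claim}

Suppose not. For large $k$ the shell between radii $\rho_k - 1$ and $\rho_k$ is close to a piece of a cusp. We may make it exactly so near its inner boundary, keeping the curvature negative. There the slopes are longer than $2\pi$. The Gromov--Thurston construction~\cite{BH} fills each with a negatively curved solid torus. This gives a negatively curved metric on $S^3$, which is absurd. The claim follows.

Take such a slope and move inward an absolute distance $d_0$. Its length $\ell$ is now at most $40e^{-d_0}$. Choose $d_0$ so that we are in a torus neck of scale $\ell$ and accuracy $\omega_1$, and so that $c_1\ell^{-2} \geq 6$. Our remaining demands on $k$ are that $\rho_k \geq d_0 + 2$ and that the claim hold. Replace the inner tube by the solid torus of Lemma~\ref{Lem:TorusCap}, with $j = 1$. The result is admissible, as it is again a link exterior away from its cores.

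Let $L$ be the length of the old core. In this paragraph constants depend only on $k$ and $K_0$. Tameness gives $L \geq c\sqrt\tau$. Either our slope is the old meridian and $\ell \geq c$, or it runs along the core and $\ell \geq cL$. The torus has area comparable to $L$, so the new core has length at least $cL$. Thus the new solid torus has bounded geometry at scale $\sqrt\tau$. In the metric $g$ it is $K_1$-bounded, for a $K_1$ not depending on $\tau$. This is the constant promised in Section~\ref{Sec:Everywhere}.

We have removed a tube of radius at least one, where $f$ is about one. At each changed or new point either $f\,dV$ has not increased or $f = 0$. So $\int f\,dV$ falls by at least $cL$. The construction gives $\int e\,dV \leq CL$ on the changed part, and the size of the move is at most $CL$. For small $\eps$ the lemma follows.
\end{proof}

\section{Showing the count is exponential}

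Fix $\eps$, then $\alpha_0$, and then $\eta$, small enough for Lemmas~\ref{Lem:Relax}, \ref{Lem:Splice}, and~\ref{Lem:Filling}. All the moves we have used are now $D$-moves for one absolute $D$.

\begin{theorem}
\label{Thm:Dismantle}
Every state of energy $\Psi$ can be reduced to the empty orbifold by $D$-moves of total size at most $\Psi/\eta$.
\end{theorem}

\begin{proof}
Consider a nonempty state. If it is not $\eta$-stable, a deformation of size one lowers the energy by at least $\eta$. If it is stable and has an active point, use Lemma~\ref{Lem:Splice}. Otherwise all points are tame, and we use Lemma~\ref{Lem:Filling}. Each time we reach a new state, and the energy falls by at least $\eta$ times the size, which is at least one. As the energy is nonnegative the process stops, and it can only stop at the empty orbifold.
\end{proof}

\begin{theorem}
\label{Thm:Main}
There is a constant $C$ so that the three-sphere has at most $C^N$ triangulations with $N$ tetrahedra.
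\end{theorem}

\begin{proof}
Let $T$ be such a triangulation. Scale up the metric of Lemma~\ref{Lem:Metric} by a fixed factor, so that it is a state. Its energy is $O(N)$. By Theorems~\ref{Thm:Dismantle} and~\ref{Thm:Tracking}, its net graph lies in a graph $H$ of bounded degree with a scheme of length $O(N)$.

Subdivide the dual graph of $T$ so that it is simple. Its vertices can be placed near the points $x_\sigma$. Attach each of them to a nearby net point of $H$ by a pendant edge. Then add the edges of the subdivided dual graph; each closes a cycle of bounded length. The enlarged graph still has bounded degree and a scheme of length $O(N)$.

By Lemma~\ref{Lem:Scheme} there are $2^{O(N)}$ such graphs, and each has $2^{O(N)}$ subgraphs. So there are $2^{O(N)}$ possible dual graphs. Finally $T$ is determined by its dual graph and a bounded amount of information at each edge.
\end{proof}

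\section{Questions and future work}

Gromov asked his question for any fixed manifold. By lifting, Theorem~\ref{Thm:Main} answers it for each three-dimensional spherical space form.

\begin{question}
Does every closed three-manifold have at most exponentially many triangulations?
\end{question}

One would need to bound the number of cuts which violate Lemma~\ref{Lem:Separate}, and to allow the process to stop at hyperbolic pieces of bounded volume.

Our moves leave the class of spheres, so they do not directly answer:

\begin{question}
Can every triangulation of $S^3$ with $N$ tetrahedra be reduced to a standard one by $O(N)$ Pachner moves?
\end{question}

Lastly, a proof giving an explicit constant would be of interest in the model of~\cite{ADJ}.

\begin{question}
What is the exponential growth rate?
\end{question}

\end{document}
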